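\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,natbib}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\wconv}{\Rightarrow}
\allowdisplaybreaks

\title{Efficient deformation estimation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
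\maketitle

\begin{abstract}
\noindent
Nonstationary spatial data are commonly modeled as $Y=\sigma\cdot Z\circ f$, with an isotropic Gaussian field $Z$, a deformation $f$, and a variance function $\sigma^2$. For constant $\sigma$, a planar deformation is known to be consistently estimable from one realization on a fine grid, but neither a limit distribution nor an efficiency bound has been available. We derive both for Mat\'ern fields of arbitrary unknown smoothness, in dimensions two and three. One linearization step around a nonparametric pilot converges at the parametric rate, in a negative Sobolev norm, to a Gaussian field governed by a system of linear elasticity. Local asymptotic normality shows that this limit is optimal. If $\sigma$ is an unknown function, the answer depends on the dimension. In the plane, $f$ is only determined up to arbitrary conformal maps. In three dimensions, only a M\"obius transformation is lost. In both cases, we estimate the remaining parameter efficiently.
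\end{abstract}

\section{Introduction}

The Mat\'ern field with smoothness $H>0$ is the centered Gaussian field $Z$ on $\R^d$ with
\begin{equation}\label{eq:matern}
\Cov(Z(y),Z(z))=K_H(y-z),\qquad K_H(y)=\int_0^\infty t^{H-1}\exp\Big(-t-\frac{|y|^2}{4t}\Big)\,dt .
\end{equation}
It is isotropic, and for $H<1$ it locally resembles a fractional Brownian field with Hurst exponent $H$. To describe data which are not isotropic, \citet{SG} proposed to deform the coordinates. Together with a site-dependent variance, this leads to the model
\begin{equation}\label{eq:model}
Y(x)=\sigma(x)\,Z(f(x)),\qquad x\in D\subset\R^d,
\end{equation}
where the diffeomorphism $f$ also absorbs the range of $Z$. Deformed fields are used in environmental statistics, for recovering shape from texture \citep{CM}, and as a description of gravitational lensing, see \citet{AC}. Frequently, the data consist of a single image. We therefore suppose that one realization is observed on the grid $D\cap n^{-1}\Z^d$, so that the sample size is of order $N=n^d$.

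For $d=1$, a functional limit theorem for the deformation is due to \citet{Perrin}. In the plane, \citet{GP} treat a restricted class of maps and a stationary field which is not isotropic. \citet{AS} estimate general planar maps by local likelihoods and quasiconformal theory. They report from experience that their local estimates are highly efficient, but do not give an asymptotic analysis. \citet{AC} prove strong consistency for $d=2$, known $H<1$, and known constant $\sigma$. Further approaches are studied by \citet{FDR} and \citet{Fournier}. Much more is known about finite-dimensional covariance parameters on a fixed domain, see \citet{LSW} for estimation and \citet{SW} for local asymptotic normality. In particular, a constant variance and a constant range cannot be separated if $d\le3$ \citep{Zhang}, in contrast to $d\geq 4$ \citep{Anderes,Pillai}.

Two basic questions about \eqref{eq:model} are, to our knowledge, open for $d\ge2$. What is the best possible limit distribution for an estimator of $f$, and which estimator attains it? And how much of $f$ can be recovered if $\sigma$ is an unknown function? We answer both for $d\in\{2,3\}$, every unknown $H>0$, and sufficiently smooth $f$ and $\sigma$. The deformation is estimable up to the following transformations of its target space, and no further.
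\begin{center}
\begin{tabular}{l|cc}
 & $d=2$ & $d=3$\\ \hline
$\sigma$ an unknown constant & similarities & similarities\\
$\sigma$ an unknown function & all conformal maps & M\"obius transformations
\end{tabular}
\end{center}
Thus, an unknown variance function costs infinitely many degrees of freedom in the plane, and only three in space. In all four cases, we construct an estimator of the identifiable parameter which satisfies a functional central limit theorem at rate $\sqrt N$, and we prove that it is asymptotically efficient.

Our construction transfers the key idea of \citet{MW}, which builds on \citet{Mies} and is related to the one-step estimator of \citet{LeCam}. They estimate the integral of a time-varying Hurst exponent by linearizing the local moments of higher-order increments around a pilot. The pilot error then enters only quadratically, the variance function may be left unspecified, and the random weights are handled by a multiplier invariance principle. We regard $f$ as the integrated parameter which belongs to the local metric $\nabla f^T\nabla f$. In contrast to integration in time, this relation is an overdetermined nonlinear system. Its linearization is a system of elasticity, and efficiency requires solving it with the Fisher information as stiffness tensor. Moreover, we do not decouple the pilot from the data by a time lag. Instead, we show that the solution operator of the system is continuous on a Sobolev space in which the noise converges.

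Section~\ref{sec:local} determines the identifiable parameter and introduces the pilot. Section~\ref{sec:lin} contains the linearized estimator, its efficiency, and a goodness-of-fit test. The Appendix lists the cited results and contains all proofs.

\section{Identifiability and local estimation}\label{sec:local}

Let $d\in\{2,3\}$, let $D$ be a bounded, connected open set with smooth boundary, and fix $x_0\in D$. We write $\sigma^2=n^{2H}e^{\kappa}$ and $\theta=(f,\kappa,H)$, so that $\kappa$ is the log-variance at the scale of the grid. This avoids the degeneracy between variance and smoothness described by \citet{BF}. We assume throughout that
\begin{equation}\label{ass:S}\tag{S}
\begin{gathered}
\|f\|_{C^s(\bar D)}\le L,\qquad \|\kappa-\kappa(x_0)\|_{C^s(\bar D)}\le L,\qquad |f(x)-f(x')|\ge |x-x'|/L,\\
0<\underline H\le H\le\overline H,\qquad\text{for some non-integer } s>\max\big(1+\tfrac d2,\ \overline H+\tfrac d4\big).
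\end{gathered}
\end{equation}
The level $\kappa(x_0)$ is unrestricted, and our limit theorems for estimators are uniform in it. Hence they include the case where $\sigma$ does not depend on $n$.

A diffeomorphism $\varphi$ is called conformal if $\nabla\varphi^T\nabla\varphi=\lambda_\varphi^2\,\Id$ for a function $\lambda_\varphi>0$. The first result extends the theorem of \citet{Zhang} from dilations to all conformal maps. See \citet{BK} for related criteria for fields defined via elliptic operators.

\begin{theorem}\label{thm:ident}
Let $(f,\sigma,H)$ and $(f',\sigma',H')$ be fixed and satisfy \eqref{ass:S}, and put $\varphi=f'\circ f^{-1}$. The two laws of $Y$ are singular unless
\[
H'=H,\qquad \varphi\text{ is conformal on }f(D),\qquad \sigma'=\sigma\cdot(\lambda_\varphi\circ f)^{-H}.
\]
If these conditions hold, the laws are equivalent on every compact subset of $D$. They are equivalent on $\bar D$ if $\varphi$ extends conformally to a neighborhood of $f(\bar D)$, which is automatic for $d=3$.
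\end{theorem}

We distinguish the model (C), where $\kappa$ is constant, from the models (V2) and (V3), where $\kappa$ is a function and $d=2$ or $d=3$. Let $\cG$ be the group of similarities in model (C), and the M\"obius group in model (V3). Its Lie algebra $\mathfrak g$ is a finite-dimensional space of polynomial vector fields, and $\gamma\in\cG$ acts by
\[
\gamma\theta=\big(\gamma\circ f,\ \kappa-2H\log\lambda_\gamma\circ f,\ H\big).
\]
We fix coordinates in the target space by requiring
\begin{equation}\label{ass:N}\tag{N}
\begin{gathered}
f(x_0)=0,\qquad \nabla f(x_0)\text{ is symmetric positive definite with determinant one},\\
\text{and, in model (V3),}\quad \nabla(\det\nabla f)(x_0)=0.
\end{gathered}
\end{equation}
If both $f$ and $\gamma\circ f$ satisfy \eqref{ass:N}, then $\gamma$ is the identity. Any other closed condition on the derivatives up to order two at $x_0$ with this property would serve as well. Let $\Theta$ be the set of parameters in the given model which satisfy \eqref{ass:S} and \eqref{ass:N}, with the $C^2$ topology.

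Let $\Delta$ be the nearest-neighbor Laplacian on $\Z^d$, and fix an integer $q\ge s/2$. In the spirit of \citet{IL}, we use the increments and local products
\[
\chi_i=\Delta^q\,[Y(\cdot/n)](i),\qquad T_i=\big(\tfrac12\chi_i(\chi_{i+k}+\chi_{i-k})\big)_{k\in\Lambda_m},
\]
where $\Lambda_m$ contains one element of each pair $\pm k\in\Z^d$ with $|k|\le m$, including $k=0$. Call $i$ admissible if the closed ball of radius $(m+q)/n$ around $i/n$ lies in $D$. For $x\in D$, put $T(x)=T_i$, where $i/n$ is the nearest admissible point.

The distribution of $T(x)$ is governed by the local parameter $\tau(x)=(g(x),\kappa(x),H)$, where $g=\nabla f^T\nabla f$. For $\tau=(g,\kappa,H)$, $a=H+\frac d2$ and $\xi\in[-\pi,\pi]^d$, define the spectral densities
\begin{equation}\label{eq:phi}
\phi_\tau(\xi)=\frac{(4\pi)^{d/2}e^\kappa}{\sqrt{\det g}}\sum_{l\in\Z^d}\int_0^\infty t^{a-1}e^{-t(\xi+2\pi l)^Tg^{-1}(\xi+2\pi l)}dt,\qquad
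\bar\phi_\tau(\xi)=\Big(\sum_{j=1}^d4\sin^2\tfrac{\xi_j}2\Big)^{2q}\phi_\tau(\xi).
\end{equation}
They depend on $\tau$ only through $(G,H)$, where $G=e^{\kappa/H}g$, and this pair is invariant under $\cG$. With $\nu$ the uniform distribution on $[-\pi,\pi]^d$, the local mean and long-run covariance of $T$ are
\[
\Gamma_k(\tau)=\int\cos(k\cdot\xi)\,\bar\phi_\tau\,d\nu,\qquad
\Omega_{kl}(\tau)=2\int\cos(k\cdot\xi)\cos(l\cdot\xi)\,\bar\phi_\tau^2\,d\nu,\qquad k,l\in\Lambda_m .
\]

For $t\ge0$, let $W^t$ be the $L^2$-Sobolev space on $D$, with norm $\|\cdot\|_t$, and let $W^{-t}$ be its dual. We fix
\[
\tfrac d2<r<\eta:=\min(s-1,2).
\]
The pilot $\tilde\theta=(\tilde f,\tilde\kappa,\tilde H)$ is a measurable minimizer of $\|T-\Gamma(\tau')\|_{-r}$ over $\theta'\in\Theta$, and an arbitrary element of $\Theta$ if no minimizer exists. It uses a fixed, sufficiently large lag $m=m_0$, which does not depend on $\theta$.

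A direction is a triple $h=(v,w,b)\in W^1\times L^2\times\R$, where $v$ is $\R^d$-valued, and $w$ is constant in model (C). Put $\|h\|^2=\|v\|_1^2+\|w\|_0^2+b^2$, and let $\cH_\theta$ be the space of directions for which $v$ is $L^2$-orthogonal to $\mathfrak g\circ f$.

\begin{proposition}\label{prop:pilot}
In the models (C) and (V3), the following holds uniformly in $\theta\in\Theta$. The pilot is consistent, and there are random $\gamma_n\in\cG$, converging in probability to the identity, such that $h_n=\gamma_n\theta-\tilde\theta$ belongs to $\cH_{\tilde\theta}$ with probability tending to one, and $\|h_n\|=o_P(N^{-1/4})$.
\end{proposition}

The transformation $\gamma_n$ absorbs the error made in matching the pointwise normalization \eqref{ass:N}. It has no effect on identifiable quantities.

\section{Linearized deformation estimation}\label{sec:lin}

A direction $h$ changes the local parameter and the local mean, to first order, by
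\[
\dot\tau_h=(\nabla f^T\nabla v+\nabla v^T\nabla f,\ w,\ b),\qquad A_\theta h=\partial_\tau\Gamma(\tau)[\dot\tau_h].
\]
For $m\ge m_0$ and $R\in L^2(D;\R^{\Lambda_m})$, consider the weighted least squares solution
\begin{equation}\label{eq:S}
S_\theta R=\operatorname*{arg\,min}_{h\in\cH_\theta}\int_D(R-A_\theta h)^T\,\Omega(\tau)^{-1}(R-A_\theta h)\,dx .
\end{equation}
Its normal equation for $v$ is a system of linear elasticity with natural boundary conditions. We propose the estimator
\begin{equation}\label{eq:est}
\widehat\theta_m=\tilde\theta+S_{\tilde\theta}\big(T-\Gamma(\tilde\tau)\big).
\end{equation}
To describe its limit, define the quadratic forms
\[
\cI_m(h)=\int_D(A_\theta h)^T\Omega(\tau)^{-1}A_\theta h\,dx,\qquad
\cI(h)=\frac12\int_D\int\big(\partial_\tau\log\phi_{\tau(x)}[\dot\tau_h(x)]\big)^2d\nu\,dx .
\]
The second one integrates the information of \citet{Whittle} over the domain. We show below that both are equivalent to $\|h\|^2$ on $\cH_\theta$. Let $\G=\sum_j\zeta_jh_j$, for independent standard normal $\zeta_j$ and an orthonormal basis $h_j$ of $(\cH_\theta,\cI)$, and define $\G_m$ in the same way from $\cI_m$. Since $r>d/2$, the series converge in
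\[
\cX=W^{1-r}\times W^{-r}\times\R .
\]

\begin{theorem}\label{thm:clt}
Consider model (C) or (V3). For every fixed $m\ge m_0$, as $n\to\infty$,
\[
\sqrt N\,(\widehat\theta_m-\gamma_n\theta)\wconv\G_m\qquad\text{in }\cX .
\]
Moreover, there is a sequence $m_n\to\infty$, not depending on $\theta$, such that $\widehat\theta=\widehat\theta_{m_n}$ satisfies
\[
\sqrt N\,(\widehat\theta-\gamma_n\theta)\wconv\G\qquad\text{in }\cX .
\]
Both limits hold uniformly in $\theta\in\Theta$ with respect to the bounded Lipschitz metric, and the limiting laws are continuous in $\theta$.
\end{theorem}

\begin{remark}
The first component of $\G$ has the Sobolev regularity of a Gaussian free field. In the plane, the exponent $1-r$ may be chosen arbitrarily close to zero. The condition $s-1>d/2$ on the local metric is the counterpart of the H\"older exponent above $1/2$ in \citet{MW}, and the theorem holds for every pilot with the properties in Proposition~\ref{prop:pilot}.
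\end{remark}

\begin{remark}\label{rem:robust}
For fixed $(f,\sigma,H)$ and $m$, the convergence is mixing in the sense of R\'enyi, see Lemma~\ref{lem:fclt}. Hence it persists if the law of $Z$ on $f(\bar D)$ is replaced by an absolutely continuous one, for instance by adding a smooth unknown mean.
\end{remark}

\subsection{Asymptotic efficiency}

Call $\theta\in\Theta$ interior if \eqref{ass:S} holds with a smaller constant $L$ and $\underline H<H<\overline H$. Call a direction smooth if $h=(u\circ f,e\circ f,b)$, with $u\in C_c^\infty(\R^d\setminus\{0\};\R^d)$ and $e\in C^\infty(\R^d)$. In this case, $\theta+h/\sqrt N\in\Theta$ for large $n$. Smooth directions are dense among all directions, because points have zero $W^1$-capacity for $d\ge2$. Let $P_{n,\theta}$ be the law of all observations.

\begin{theorem}\label{thm:lan}
In each of the three models, let $\theta$ be interior. There are random variables $L_n(h)$, linear in the smooth direction $h$, such that under $P_{n,\theta}$,
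\[
\log\frac{dP_{n,\theta+h/\sqrt N}}{dP_{n,\theta}}=L_n(h)-\tfrac12\,\cI(h)+o_P(1),\qquad L_n(h)\wconv\mathcal N(0,\cI(h)).
\]
\end{theorem}

To formulate efficiency without reference to $\gamma_n$, let $\Psi(\theta)$ be a real functional of $(f,H)$ which is invariant under $\cG$. We assume that, uniformly in $\theta\in\Theta$ and for small $\|v\|_{C^1}+|b|$,
\begin{equation}\label{eq:Psi}
\Psi(\theta+h)=\Psi(\theta)+\langle\psi_\theta,h\rangle+O(\|h\|^2),
\end{equation}
where $\psi_\theta\in W^{r-1}\times\{0\}\times\R$ is continuous in $\theta$. One example is $H$ itself. Another one is a contrast of the deformed distances,
\[
\Psi(\theta)=\iint\omega(x,x')\log|f(x)-f(x')|\,dx\,dx',
\]
for a smooth weight $\omega$ which vanishes near the diagonal. It is invariant if $\omega$ has integral zero in model (C), and vanishing marginals in model (V3).

\begin{theorem}\label{thm:eff}
Consider model (C) or (V3), and put $\widehat\Psi=\Psi(\tilde\theta)+\langle\psi_{\tilde\theta},\widehat\theta-\tilde\theta\rangle$. Uniformly in $\theta\in\Theta$,
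\[
\sqrt N\,(\widehat\Psi-\Psi(\theta))\wconv\mathcal N(0,V_\theta),\qquad V_\theta=\sup_{0\neq h\in\cH_\theta}\frac{\langle\psi_\theta,h\rangle^2}{\cI(h)},
\]
and $V_{\tilde\theta}\to V_\theta$ in probability. At every interior $\theta$, the estimator $\widehat\Psi$ is regular along smooth directions, and the limit law of any other regular estimator is a convolution of $\mathcal N(0,V_\theta)$ with a probability measure. No estimator, regular or not, has local asymptotic minimax quadratic risk below $V_\theta$.
\end{theorem}

In model (V2), Theorem~\ref{thm:ident} leaves only $(G,H)$ to be estimated. Equivalently, we may use $\varpi=(\mu,\kappa^*,H)$, with the complex dilatation $\mu=\bar\partial f/\partial f$ and $\kappa^*=\kappa+\frac H2\log\det g$. We regard $\Gamma$, $\Omega$ and $\phi$ as functions of $\varpi(x)$, and replace $\cH_\theta$ by the space $L^2(D;\mathbb C)\times L^2\times\R$ of all perturbations of $\varpi$. Then \eqref{eq:S} and \eqref{eq:est} define an estimator $\widehat\varpi_m$, and $\cI$ defines a Gaussian element $\G^*$.

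\begin{theorem}\label{thm:plane}
In model (V2), there is a sequence $m_n\to\infty$ such that $\sqrt N(\widehat\varpi_{m_n}-\varpi)\wconv\G^*$ in $W^{-r}\times W^{-r}\times\R$, uniformly in $\theta\in\Theta$. At interior points, every continuous linear functional of $\widehat\varpi_{m_n}$ is efficient in the sense of Theorem~\ref{thm:eff}.
\end{theorem}

\subsection{Application to goodness-of-fit testing}

The testing scheme of \citet{MW} carries over to the models (C) and (V3). Let $\mathcal F_0$ be a nonempty, $C^2$-closed set of maps satisfying \eqref{ass:S} and \eqref{ass:N}, and consider
\[
\mathbb H_0:f\in\mathcal F_0\qquad\leftrightarrow\qquad\mathbb H_1:f\notin\mathcal F_0 .
\]
The choice of the affine maps gives a test for a stationary correlation function, which in model (V3) is robust to a non-constant variance. Let $\mathcal U\subset\cG$ be a compact neighborhood of the identity whose elements have no pole in $\{|y|\le 2L\}$. With $\widehat f$ the first component of $\widehat\theta$, put
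\[
\widehat Q=\inf\big\{\|\widehat f-\gamma\circ f_0\|_{1-r}:\ f_0\in\mathcal F_0,\ \gamma\in\mathcal U\big\}.
\]

\begin{proposition}\label{prop:gof}
Let $c_\alpha(\theta)$ be the $1-\alpha$ quantile of the $W^{1-r}$ norm of the first component of $\G$. Under $\mathbb H_0$, we have $\limsup_n P(\sqrt N\,\widehat Q>c_\alpha(\tilde\theta))\le\alpha$. Under $\mathbb H_1$, this probability tends to one.
\end{proposition}

\section{Discussion}

A single realization allows for efficient inference on the deformation at the parametric rate, without knowledge of the smoothness $H$. Whether the deformation can be separated from a variance function is decided by the rigidity of conformal maps. For $d=3$, the confounding of variance and range is therefore only a finite-dimensional phenomenon in the model \eqref{eq:model}.

Several limitations remain. We do not claim that the smoothness condition in \eqref{ass:S} is necessary. The lag $m_0$ and the sequence $m_n$ are not explicit, and we have not addressed the computation of the pilot, which solves a nonconvex problem. Irregular designs and measurement errors are not covered. Finally, the restriction $d\le3$ is essential for Theorem~\ref{thm:ident}, since the range becomes identifiable in higher dimensions.

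\appendix
\section{Auxiliary results}\label{sec:aux}

We use the following known results.

\begin{description}
\item[(K)] \emph{Korn inequalities.} On a bounded connected Lipschitz domain, the $W^1$ distance of a vector field $u$ from the infinitesimal rigid motions is at most $C\|\nabla u+\nabla u^T\|_{L^2}$. For $d\ge3$, its distance from the Lie algebra of the M\"obius group is bounded in the same way by the trace-free part of $\nabla u+\nabla u^T$ \citep{Resh,Dain}.

\item[(L)] \emph{Liouville's theorem.} A conformal $C^1$ map on a connected open subset of $\R^3$ is a M\"obius transformation \citep{Hartman}. In any dimension, it is a similarity if $\lambda_\varphi$ is constant.

\item[(R)] \emph{Elliptic regularity.} Let $\cA$ be a smooth symmetric coefficient tensor on $\bar D$ with $\int\cA\nabla v:\nabla v\ge c\|v\|_1^2-C\|v\|_0^2$ on $W^1$. If $z\in W^1$ satisfies
\begin{equation}\label{eq:neumann}
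\int_D\cA\nabla z:\nabla v=\int_D(F:\nabla v+\psi\cdot v)\qquad\text{for all }v\in W^1,
\end{equation}
then $\|z\|_{t+1}\le C(\|F\|_t+\|\psi\|_{t-1}+\|z\|_1)$ for $1\le t\le2$. For $t=1,2$, this is \citet[Thm.~4.18]{McLean}, and the remaining cases follow by interpolation.

\item[(F)] \emph{Feldman--H\'ajek theorem.} Two centered continuous Gaussian fields on a compact set have equivalent laws if their reproducing kernel Hilbert spaces agree, with equivalent norms, and the difference of the covariance functions lies in the Hilbert tensor square of this space \citep[Thm.~2.25]{DZ}.

\item[(H)] \emph{Convolution and minimax theorems.} Let experiments be locally asymptotically normal over an inner product space, and let a real parameter have a continuous linear derivative with squared norm $V$. Then the limit law of every regular estimator has $\mathcal N(0,V)$ as a convolution factor, and the local asymptotic minimax quadratic risk is at least $V$ \citep[Thms.~3.11.2 and 3.11.5]{VW}.
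\end{description}

\section{Proofs}

Multiplying $Y$ by a constant shifts $\kappa$, $\tilde\kappa$ and the corresponding component of $\widehat\theta_m$ by the same amount, and leaves $\cI_m$ and $\cI$ unchanged. We may therefore assume $\kappa(x_0)=0$. The sets $\Theta_c=\{\theta\in\Theta:|\kappa(x_0)|\le c\}$ are compact. Thus, to show that a limit holds uniformly and is continuous in $\theta$, it suffices to establish it along all sequences $\theta_n\to\theta$ in $\Theta_0$. The arguments for the estimators below apply to such sequences, and we suppress the index. Constants do not depend on $n$ or $\theta$, but may depend on $m$.

\subsection{Preliminaries}

The first two lemmas do not use \eqref{ass:N}. They are the spatial counterparts of the moment bounds and the invariance principle in \citet{MW}.

\begin{lemma}\label{lem:moments}
Whenever the closed balls of radius $q/n$ around $i/n$ and $j/n$ lie in $D$,
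\begin{equation}\label{eq:decay}
|\Cov(\chi_i,\chi_j)|\le C(1+|i-j|)^{2H-2s}.
\end{equation}
For fixed $k$ with $|k|\le m$, and uniformly in admissible $i$,
\[
\E\chi_i\chi_{i+k}=\Gamma_k(\tau(\tfrac in))+o(1),\qquad \E T_i=\Gamma(\tau(\tfrac in))+o(N^{-1/2}).
\]
\end{lemma}

\begin{proof}
Substituting $t=\ell^2$ in \eqref{eq:matern} gives
\begin{equation}\label{eq:scales}
\begin{split}
\Cov(Y(x),Y(x'))&=2\int_0^\infty(n\ell)^{2H}e^{-\ell^2}E_\ell(x,x')\,\frac{d\ell}\ell,\\
E_\ell(x,x')&=\exp\Big(\frac{\kappa(x)+\kappa(x')}2-\frac{|f(x)-f(x')|^2}{4\ell^2}\Big).
\end{split}
\end{equation}
Let $\Delta_{ij}$ apply the filter $\Delta^q$ to the first argument at $i/n$, and to the second one at $j/n$. The filter annihilates polynomials of degree less than $2q$, and $2q\ge s$. With step size $\varepsilon\le1$, it thus maps a composition $\Phi\circ U$ to a number of order $\varepsilon^s\|\Phi\|_{C^{2q}}$, provided that $U$ is bounded in $C^s$ on a ball containing the stencil. Using this once in each argument, we find:
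\begin{equation}\label{eq:filter}
\text{the double filter maps }\Phi(U(u),U'(u'))\text{ to }O\big(\varepsilon^{2s}\|\Phi\|_{C^{4q}}\big).
\end{equation}

For $\ell>1/n$, put $x=i/n+(\ell\wedge1)u$ and $U(u)=\big((f(x)-f(i/n))/\ell,\ \kappa(x)\big)$, and define $U'$ in the same way around $j/n$. Both are bounded in $C^s$, and $E_\ell=\Phi(U,U')$. By the lower Lipschitz bound on $f$, all derivatives of $\Phi$ are $O(\exp(-c|i-j|^2/(n\ell)^2))$ on bounded sets. Hence
\[
|\Delta_{ij}E_\ell|\le C\big(1+n(\ell\wedge1)\big)^{-2s}\exp\Big(-\frac{c|i-j|^2}{(1+n\ell)^2}\Big).
\]
For $\ell\le1/n$, this bound holds term by term. Integration in \eqref{eq:scales} yields \eqref{eq:decay}, since $|i-j|\le Cn$.

Next, let $E^0_\ell$ be $E_\ell$ with $f$ linearized and $\kappa$ frozen at $i/n$. Taking the Fourier transform of the Gaussian kernel shows that
\[
\Gamma_k(\tau(\tfrac in))=2\int_0^\infty(n\ell)^{2H}\Delta_{i,i+k}E_\ell^0\,\frac{d\ell}\ell .
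\]
Here and in \eqref{eq:scales}, the scales $\ell\ge1$ contribute $O(n^{2H-2s})$ after filtering. For $1/n<\ell<1$, rescale both arguments around $i/n$. In the $C^s$ norm, and with all derivatives evaluated at $i/n$,
\[
U(u)=\big(\nabla f\,u,\ \kappa\big)+\ell\,\big(\tfrac12\nabla^2f[u,u],\ \nabla\kappa\cdot u\big)+O(\ell^\eta).
\]
By Taylor's formula and \eqref{eq:filter}, $E_\ell=E^0_\ell+\ell E^1_\ell$ up to a remainder whose filtered value is $O(\ell^\eta(n\ell)^{-2s})$, where
\[
E^1_\ell=E^0_\ell\cdot\Big[\tfrac12\nabla\kappa\cdot(u+u')-\tfrac14\nabla f(u-u')\cdot\big(\nabla^2f[u,u]-\nabla^2f[u',u']\big)\Big].
\]
This function is odd in $(u,u')$, so it is annihilated by $\Delta_{i,i+k}+\Delta_{i,i-k}$. For $\ell\le1/n$, we expand in the same way in powers of $1/n$. This is uniform in $\ell$, because the derivatives of $y\mapsto\exp(-|y|^2/(2n\ell)^2)$ are bounded on $\{|y|\ge c\}$, and for coinciding grid points only $\kappa$ is involved. Since $e^{-\ell^2}=1+O(\ell^2)$, we arrive at
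\[
|\E T_i-\Gamma(\tau(\tfrac in))|\le Cn^{2H-2s}+C\int_0^1\frac{(n\ell)^{2H}(\ell+\frac1n)^\eta}{(1+n\ell)^{2s}}\,\frac{d\ell}\ell\le Cn^{-\min(\eta,\,2s-2H)}\log n .
\]
Both exponents exceed $d/2$ by \eqref{ass:S}. Without symmetrization, the same bound holds with $1$ in place of $\eta$.
\end{proof}

\begin{lemma}\label{lem:fclt}
For fixed $m$, we have $\sqrt N(T-\Gamma(\tau))\wconv\W$ in $W^{-r}$, where $\W$ is centered Gaussian with $\Var\langle\W,\varphi\rangle=\int_D\varphi^T\Omega(\tau)\varphi\,dx$. For fixed $\theta$, the convergence is mixing.
\end{lemma}

\begin{proof}
Let $Q_i$ be the set on which $T=T_i$. It has diameter $O(1/n)$, and outside a boundary layer of volume $O(1/n)$, it is a cube centered at $i/n$. The function $\Gamma(\tau(i/n))-\Gamma(\tau(x))$ is $O(1/n)$ on $Q_i$, and has average $O(n^{-\eta})$ on each cube. By the Poincar\'e inequality on the cubes, its integral against $\varphi$ is at most $Cn^{-\eta}\|\varphi\|_\infty+Cn^{-2}\|\varphi\|_1$. Together with Lemma~\ref{lem:moments}, this gives $\|\E T-\Gamma(\tau)\|_{-r}=o(N^{-1/2})$.

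The variable $X_n(\varphi)=\sqrt N\langle T-\E T,\varphi\rangle$ is the centered version of a quadratic form $\chi^TB\chi$, with a symmetric band matrix $B$. The bound \eqref{eq:decay} is square summable, since $4(s-\overline H)>d$. Isserlis' formula and the Schur test therefore yield $\Var X_n(\varphi)\le C\|\varphi\|_0^2$. For $d/2<r'<r$, the embedding $W^{r'}\subset L^2$ is Hilbert--Schmidt. Hence $\E\|X_n\|_{-r'}^2\le C$, and $X_n$ is tight in $W^{-r}$.

For $\varphi\in W^r\subset C(\bar D)$, Lemma~\ref{lem:moments}, dominated convergence and Parseval's identity show that $\Var X_n(\varphi)\to\int\varphi^T\Omega(\tau)\varphi$. Moreover, $\|B\|_{\rm op}=O(N^{-1/2})$, and summing \eqref{eq:decay} over $j$ gives $\|\Cov(\chi)\|_{\rm op}=o(N^{1/2})$. Thus $X_n(\varphi)$ is a weighted sum of independent centered $\chi^2_1$ variables whose largest weight tends to zero, and Lindeberg's theorem applies. For the same reason, projecting out finitely many fixed values of $Z$ changes $X_n(\varphi)$ by $o_P(1)$. The projected form is independent of these values, which proves mixing.
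\end{proof}

Write $I^m_\tau[\dot\tau]$ and $I_\tau[\dot\tau]$ for the integrands of $\cI_m$ and $\cI$ with respect to $dx$.

\begin{lemma}\label{lem:info}
For $H<s-d/4$, the maps $\Gamma$ and $\Omega$ are smooth and $\Omega$ is positive definite. For any compact set of such pairs $(G,H)$, there is $m_0$ such that $(G,H)\mapsto\Gamma$ is an injective immersion on this set for all $m\ge m_0$. On the same set, $(1-\varepsilon_m)I_\tau\le I^m_\tau\le I_\tau$ with $\varepsilon_m\to0$.
\end{lemma}

\begin{proof}
The function $\bar\phi_\tau$ is positive for $\xi\ne0$. Up to logarithmic factors, it is $O(|\xi|^{4q-2H-d})$ together with its $\tau$-derivatives, and hence square integrable. This gives the first claim. As $\xi\to0$, the term $l=0$ dominates in \eqref{eq:phi}, so that
\[
\log\phi_\tau(\xi)=c(H)-\tfrac12\log\det G-a\log(\xi^TG^{-1}\xi)+o(1),
\]
and this expansion may be differentiated in $(G,H)$. The coefficient of $\log|\xi|$ determines $H$. The angular dependence then determines $G$ up to a factor, and the constant term determines the factor because $a\ne d/2$. The same three steps show that $\partial\log\phi_\tau\equiv0$ forces $(\dot G,\dot H)=0$. Thus the full sequence $(\Gamma_k)_{k\in\Z^d}$ separates points and tangent vectors. By compactness, finitely many lags separate all tangent vectors, and hence all sufficiently close pairs of points. By compactness again, finitely many lags separate the remaining pairs.

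Finally, $\Omega/2$ is the Gram matrix of the functions $\cos(k\cdot\xi)\bar\phi_\tau$, $k\in\Lambda_m$, in $L^2(\nu)$. Hence $2I^m_\tau[\dot\tau]$ is the squared norm of the projection of $\partial_\tau\log\phi_\tau[\dot\tau]$ onto their span. If an even $F\in L^2(\nu)$ is orthogonal to all these spans, then the Fourier coefficients of $F\bar\phi_\tau\in L^1(\nu)$ vanish, so $F=0$. Therefore $I^m_\tau\uparrow I_\tau$. As $I_\tau$ is continuous and positive definite in $(\dot G,\dot H)$, Dini's theorem completes the proof.
\end{proof}

We choose $c_0$ so large that $\int_D\Gamma_0(\tau')\,dx\big/\int_D\Gamma_0(\tau)\,dx\in[\frac12,2]$ implies $\theta'\in\Theta_{c_0}$, for all $\theta\in\Theta_0$ and $\theta'\in\Theta$. We then take $m_0$ from Lemma~\ref{lem:info}, for the set of all values of $(G(x),H)$ on $\Theta_{c_0}$.

The next lemma allows us to treat $S_{\tilde\theta}$ as a random multiplier.

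\begin{lemma}\label{lem:S}
Consider model (C) or (V3), and let $m\ge m_0$.
\begin{enumerate}
\item[(a)] For all $\theta\in\Theta_{c_0}$ and $h\in\cH_\theta$, we have $\|h\|\le C\|A_\theta h\|_0$.
\item[(b)] The map $(\theta,R)\mapsto S_\theta R$ extends to a continuous map $\Theta_{c_0}\times W^{-r}\to\cX$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $u=v\circ f^{-1}$. By Lemma~\ref{lem:info}, $|A_\theta h|$ is pointwise comparable to $|\dot G|+|b|$, and thus to
\begin{equation}\label{eq:strain}
\big|(\nabla u+\nabla u^T)\circ f+\tfrac wH\Id\big|+|b| .
\end{equation}
We apply (K) on $f(D)$. In model (C), we use the first inequality for $u(y)+\frac w{2H}y$, and in model (V3) the second inequality for $u$. In both cases, the $W^1$ distance of $u$ from $\mathfrak g$ is at most $C\|A_\theta h\|_0$. Let $\Pi_f$ be the $L^2$ projection onto $\mathfrak g\circ f$. Using \eqref{eq:strain} once more to bound $w$, we obtain
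\begin{equation}\label{eq:coercive}
\|h\|\le C\big(\|A_\theta h\|_0+\|\Pi_fv\|_0\big)\qquad\text{for all directions }h.
\end{equation}
This inequality is stable under small changes of $\theta$, so the constant is uniform by compactness. By \eqref{eq:strain}, the kernel of $A_\theta$ consists of the directions generated by $\mathfrak g$, and it is a complement of $\cH_\theta$.

(b) \underline{Step (i): Regularity for H\"older coefficients.} Suppose that $\cA$ is bounded in $C^\eta$, and that $\cA$ and all its frozen versions $\cA(x_1)$, $x_1\in\bar D$, satisfy the coercivity condition of (R) with common constants. We claim that (R) remains valid for $t=r$. Since $1<r<\eta\le2$, the Slobodeckij form of the norm gives the product estimate
\begin{equation}\label{eq:product}
\|\beta F\|_r\le C\|\beta\|_\infty\|F\|_r+C\|\beta\|_{C^\eta}\|F\|_1 .
\end{equation}
Assume first that $z\in W^{r+1}$, and let $\zeta$ be a smooth cutoff supported in a small ball around $x_1$. Then $\zeta z$ solves \eqref{eq:neumann} with the coefficient $\cA(x_1)$ and the data
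\[
\zeta F+\cA(z\otimes\nabla\zeta)+(\cA(x_1)-\cA)\nabla(\zeta z),\qquad \zeta\psi+(F-\cA\nabla z)\nabla\zeta .
\]
We apply (R), whose constant is uniform over the compact set of frozen coefficients. By \eqref{eq:product}, the term with $\cA(x_1)-\cA$ is at most $\varepsilon\|\zeta z\|_{r+1}+C\|z\|_2$, and for a small ball the first part can be absorbed. A partition of unity gives $\|z\|_{r+1}\le C(\|F\|_r+\|\psi\|_{r-1}+\|z\|_2)$. Since $r+1>2$, interpolation replaces $\|z\|_2$ by $\|z\|_1$.

For general $z\in W^1$, approximate $\cA$ uniformly by smooth coefficients which are bounded in $C^\eta$. Add a large multiple of $\int z\cdot v$ to both sides of \eqref{eq:neumann}, and solve the resulting coercive problems with the right-hand side held fixed. The solutions lie in $W^{r+1}$ by (R), obey the bound just proved, and converge to $z$ in $W^1$. This proves the claim.

\underline{Step (ii): Duality.} Let $\psi=(\psi_1,\psi_2,\psi_3)$ be a unit vector in $W^{r-1}\times W^r\times\R$, and write $\cI_m(\cdot,\cdot)$ for the bilinear form of $\cI_m$. By (a), there is $z=(z_1,z_2,z_3)\in\cH_\theta$ with $\|z\|\le C$ and $\cI_m(z,h)=\langle\psi,h\rangle$ on $\cH_\theta$. The normal equations of \eqref{eq:S} yield
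\begin{equation}\label{eq:dual}
\langle\psi,S_\theta R\rangle=\cI_m(z,S_\theta R)=\langle\Omega(\tau)^{-1}A_\theta z,R\rangle .
\end{equation}
Subtract from $\psi_1$ a bounded element of $\mathfrak g\circ f$, chosen so that $\psi$ vanishes on the kernel of $A_\theta$. The equation for $z$ then holds for all directions $h$.

In model (C), $z_2$ and $z_3$ are bounded numbers. Hence $z_1$ solves \eqref{eq:neumann} with $\|F\|_r\le C$ and $\cA X:X=I^m_\tau[(\nabla f^TX+X^T\nabla f,0,0)]$. In model (V3), varying $w$ expresses $z_2$ pointwise as a linear function of $\psi_2$, $\nabla z_1$ and $z_3$, with $C^\eta$ coefficients. After eliminating $z_2$, we again obtain \eqref{eq:neumann} with $\|F\|_r\le C$, now with $\cA X:X=\min_wI^m_\tau[(\nabla f^TX+X^T\nabla f,w,0)]$. In both cases, $\cA$ and its frozen versions are coercive by \eqref{eq:strain} and (K), applied on $f(D)$ and on linear images of $D$. Step (i) gives $\|z_1\|_{r+1}+\|z_2\|_r\le C$. By \eqref{eq:product} and \eqref{eq:dual},
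\[
\|S_\theta R\|_\cX\le C\|R\|_{-r}.
\]

\underline{Step (iii): Continuity.} For $R\in L^2$, the direction $S_\theta R$ minimizes the sum of the criterion in \eqref{eq:S} and $\|\Pi_fv\|_0^2$ over all directions. This quadratic functional is uniformly coercive by \eqref{eq:coercive}, and its coefficients are continuous in $\theta$. Hence $S_\theta R$ is continuous in $\theta$. Since $L^2$ is dense in $W^{-r}$, the uniform bound of Step (ii) yields the assertion.
\end{proof}

The reproducing kernel Hilbert space $\cK$ of $Z$ is the Sobolev space of order $a=H+\frac d2$ on $\R^d$, since the spectral density of $Z$ is proportional to $(1+|\xi|^2)^{-a}$. Let $\|\cdot\|_*$ be the norm of $\cK\otimes\cK$.

\begin{lemma}\label{lem:tensor}
Let $M_\ell$, $0<\ell\le1$, be smooth functions supported in a fixed compact subset of $\R^{2d}$, such that $|\partial^\beta M_\ell(y,z)|\le C_\beta\ell^{-|\beta|}\exp(-c|y-z|^2/\ell^2)$ for all multi-indices $\beta$. Then $\ell^{2H}\|M_\ell\|_*\le C\ell^{-d/2}$.
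\end{lemma}

\begin{proof}
The Sobolev norm of $M_\ell$ of order $t$ on $\R^{2d}$ is $O(\ell^{d/2-t})$. This is immediate for integer $t$, and follows by interpolation otherwise. The norm of order $2a=2H+d$ dominates $\|\cdot\|_*$.
\end{proof}

\subsection{Identifiability and local estimation}

\begin{proof}[Proof of Theorem \ref{thm:ident}]
Apply Lemma~\ref{lem:fclt} to $n^HY$. It shows that $n^{2H}T$ converges in probability to the nonzero function $\Gamma(g,\log\sigma^2,H)$. By Lemma~\ref{lem:info}, the two laws are therefore singular unless $H=H'$ and $\sigma^{2/H}g=\sigma'^{2/H}g'$. These identities are equivalent to the stated conditions.

For the converse, let $\varphi$ be conformal on a connected neighborhood of a compact set $E$, and put $\lambda=\lambda_\varphi$. For $d=3$, we may take $E=f(\bar D)$ by (L). It suffices to show that $Z$ and $Z'=\lambda^{-H}Z\circ\varphi$ have equivalent laws on $E$. Sobolev spaces are locally invariant under smooth diffeomorphisms and smooth multipliers. Hence the two reproducing kernel Hilbert spaces on $E$ agree, with equivalent norms.

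The ratio $\varrho(y,z)=|\varphi(y)-\varphi(z)|^2/|y-z|^2$ extends smoothly and positively across the diagonal. For $d=2$, it is the squared modulus of a difference quotient of the holomorphic function $\varphi$ or $\bar\varphi$. For M\"obius maps, it equals $\lambda(y)\lambda(z)$. The function $\varrho_0(y,z)=\varrho(y,z)/(\lambda(y)\lambda(z))$ is symmetric and equals one on the diagonal, so $\varrho_0-1$ vanishes there to second order. The substitution $t=\varrho\ell^2$ in \eqref{eq:matern} gives
\[
\Cov(Z'(y),Z'(z))-K_H(y-z)=2\int_0^\infty\ell^{2H}\big[\varrho_0^He^{-\varrho\ell^2}-e^{-\ell^2}\big]e^{-|y-z|^2/(4\ell^2)}\,\frac{d\ell}\ell .
\]
Multiply by a smooth cutoff which equals one on $E\times E$. For $\ell\le1$, the product of the bracket and the Gaussian factor is $\ell^2M_\ell$, with $M_\ell$ as in Lemma~\ref{lem:tensor}. For $\ell>1$, its norm is $O(e^{-c\ell^2})$. The difference of the covariances thus has an extension with
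\[
\|\cdot\|_*\le C+C\int_0^1\ell^{2-d/2}\,\frac{d\ell}\ell<\infty,
\]
because $d\le3$. The claim follows from (F).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pilot}]
By Lemma~\ref{lem:fclt}, $\|T-\Gamma(\tau)\|_{-r}=O_P(N^{-1/2})$. Testing the component $k=0$ against the constant function shows that, with probability tending to one, every $\theta'$ which fits at least as well as $\theta$ lies in $\Theta_{c_0}$. On this event a minimizer exists, and $\delta=\Gamma(\tau)-\Gamma(\tilde\tau)$ satisfies $\|\delta\|_{-r}=O_P(N^{-1/2})$. As $\delta$ is bounded in $C^\eta$, which embeds compactly into $W^r$, we also have $\|\delta\|_r=o_P(1)$. Therefore, in all three models,
\begin{equation}\label{eq:quarter}
\|\delta\|_0^2\le\|\delta\|_{-r}\|\delta\|_r=o_P(N^{-1/2}).
\end{equation}

In the models (C) and (V3), the map $\theta'\mapsto\Gamma(\tau')$ is injective on $\Theta_{c_0}$, by Lemma~\ref{lem:info}, (L) and \eqref{ass:N}. It is continuous on a compact set, so $\tilde\theta\to\theta$ in probability.

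For a basis $X_j$ of $\mathfrak g$, consider the equations $\langle\gamma\circ f-\tilde f,X_j\circ\tilde f\rangle=0$. At $\tilde f=f$ and $\gamma$ the identity, their derivative in $\gamma$ is the invertible Gram matrix of the $X_j\circ f$. The implicit function theorem provides solutions $\gamma_n$ which converge to the identity. Thus $h_n=(v,w,b)=\gamma_n\theta-\tilde\theta$ lies in $\cH_{\tilde\theta}$ and tends to zero in $C^2$. Since $\gamma_n\theta$ and $\theta$ have the same local mean, Taylor's formula gives, for any fixed $m$,
\begin{equation}\label{eq:taylor}
\Gamma(\tau)-\Gamma(\tilde\tau)=A_{\tilde\theta}h_n+\rho_n,\qquad|\rho_n|\le C\big(|\nabla v|^2+w^2+b^2\big).
\end{equation}
For $m=m_0$, Lemma~\ref{lem:S}(a) yields $\|h_n\|\le C\|\delta\|_0+o_P(1)\|h_n\|$, and \eqref{eq:quarter} completes the proof.
\end{proof}

\subsection{Linearized deformation estimation}

\begin{proof}[Proof of Theorem \ref{thm:clt}]
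As $h_n\in\cH_{\tilde\theta}$, we have $S_{\tilde\theta}A_{\tilde\theta}h_n=h_n$. Inserting \eqref{eq:taylor} into \eqref{eq:est}, the linear part of the pilot error cancels:
\[
\widehat\theta_m-\gamma_n\theta=S_{\tilde\theta}\big(T-\Gamma(\tau)+\rho_n\big).
\]
Because $r>d/2$, Proposition~\ref{prop:pilot} gives $\|\rho_n\|_{-r}\le C\|\rho_n\|_{L^1}\le C\|h_n\|^2=o_P(N^{-1/2})$. Lemma~\ref{lem:fclt}, Lemma~\ref{lem:S}(b) and the continuous mapping theorem show that
\[
\sqrt N(\widehat\theta_m-\gamma_n\theta)\wconv S_\theta\W .
\]
By \eqref{eq:dual}, $\Var\langle\psi,S_\theta\W\rangle=\cI_m(z)$, which is the squared norm of $\psi$ as a functional on $(\cH_\theta,\cI_m)$. Hence $S_\theta\W$ has the law of $\G_m$.

The convergence is uniform in $\theta$ for each $m$. Thus there is a sequence $m_n\to\infty$ along which the bounded Lipschitz distance to $\G_{m_n}$ tends to zero uniformly. By Lemma~\ref{lem:info}, the covariance operators satisfy
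\[
\Cov(\G)\le\Cov(\G_m)\le(1-\varepsilon_m)^{-1}\Cov(\G).
\]
So $\G_m$ has the law of $\G$ plus an independent Gaussian element with second moment at most $\frac{\varepsilon_m}{1-\varepsilon_m}\E\|\G\|_\cX^2$. This tends to zero uniformly in $\theta$, which proves the second limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lan}]
Dividing $Y$ by $e^{\kappa/2}$ changes neither the likelihood ratio nor $\cI$, so let $\kappa=0$. Let $\Sigma_\varepsilon$ be the covariance matrix of the observations under $\theta+\varepsilon h$, and $\Sigma=\Sigma_0$. Put $\|M\|_\Sigma=\|\Sigma^{-1/2}M\Sigma^{-1/2}\|_F$, and denote derivatives at $\varepsilon=0$ by a dot. For $J\ge3$, split the integral \eqref{eq:scales} at $\ell=J/n$. This gives $\Sigma_\varepsilon=\Sigma_\varepsilon^<+\Sigma_\varepsilon^>$, with two positive semidefinite parts. Throughout, $|\varepsilon|\le N^{-1/2}$ and $p\in\{1,2\}$.

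\underline{Step (i): Large scales.} In the coordinates $y=f(x)$ and $z=f(x')$, the integrand of \eqref{eq:scales} is
\[
(n\ell)^{2H+2\varepsilon b}\exp\Big(-\ell^2+\varepsilon\,\frac{e(y)+e(z)}2-\frac{|y-z+\varepsilon(u(y)-u(z))|^2}{4\ell^2}\Big).
\]
Multiply by a smooth cutoff which equals one on $f(\bar D)^2$. For $J/n\le\ell\le1$, the $p$-th derivative in $\varepsilon$ has the form $(n\ell)^{2H}\log^2(n\ell)M_\ell$, with $M_\ell$ as in Lemma~\ref{lem:tensor}, uniformly in $n$ and $\varepsilon$. For $\ell>1$, its norm $\|\cdot\|_*$ is $O(n^{2H}e^{-\ell^2/2}\log^2n)$. Restriction to a subset is a contraction of reproducing kernel Hilbert spaces, so $\|M\|_\Sigma\le n^{-2H}\|M\|_*$. Hence
\begin{equation}\label{eq:long}
\|\partial_\varepsilon^p\Sigma_\varepsilon^>\|_\Sigma\le C\int_{J/n}^1\ell^{-d/2}\log^2(n\ell)\,\frac{d\ell}\ell+C\log^2n\le C\sqrt N\,J^{-d/2}\log^2J+C\log^2n .
\end{equation}

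\underline{Step (ii): Small scales.} The entries of $\Sigma^<$ and $\partial_\varepsilon^p\Sigma^<_\varepsilon$ are bounded by $C_J\exp(-c_J|i-j|^2)$, so their operator norms are at most $C_J$. For $\ell\le c/n$ with $c$ small, the matrix $E_\ell$ is diagonally dominant. Thus $\Sigma\ge\Sigma^<\ge c\,\Id$.

Let $\phi^J_\tau$ be given by \eqref{eq:phi} with the integral restricted to $t\le J^2$. For indices at bounded distance from $nx$, $x\in D$, the entries of $\Sigma^<$ and $\dot\Sigma^<$ converge to those of the convolution operators on $\Z^d$ with symbols $\phi^J_{\tau(x)}$ and $\partial_\tau\phi^J_{\tau(x)}[\dot\tau_h(x)]$. Because of the off-diagonal decay, the same holds for finite products. For every polynomial $P$, we thus have
\[
\frac1N\tr\big[(P(\Sigma^<)\dot\Sigma^<)^2\big]\to\int_D\int\big(P(\phi^J_\tau)\,\partial_\tau\phi^J_\tau[\dot\tau_h]\big)^2d\nu\,dx .
\]
Approximate $1/t$ by polynomials, uniformly on a compact subinterval of $(0,\infty)$ which contains the spectra and the values of the symbols. This yields
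\begin{equation}\label{eq:short}
\frac1{2N}\|\dot\Sigma^<\|_\Sigma^2\le\frac1{2N}\|\dot\Sigma^<\|_{\Sigma^<}^2\to\frac12\int_D\int\big(\partial_\tau\log\phi^J_\tau[\dot\tau_h]\big)^2d\nu\,dx .
\end{equation}

As $J\to\infty$, the right-hand side tends to $\cI(h)$ by dominated convergence, because $|\partial_\tau\log\phi^J_\tau|\le C(1+|\log|\xi||)$ uniformly in $J$. Indeed, $\phi_\tau^J\ge c$, and the terms $l\ne0$ in \eqref{eq:phi} have a bounded total derivative. The logarithmic derivative of the term $l=0$ is at most $C(1+\beta\,\E t+\E|\log t|)$, where $\beta=\xi^Tg^{-1}\xi\le C$, and $t$ has a density proportional to $t^{a-1}e^{-\beta t}$ on $(0,J^2)$. Here $\beta\,\E t\le a$ and $\E|\log t|\le C+\log(1+a/\beta)$.

\underline{Step (iii): Expansion of the likelihood.} Put $B_n=N^{-1/2}\Sigma^{-1/2}\dot\Sigma\Sigma^{-1/2}$, which is linear in $h$. Its small-scale part has operator norm at most $C_JN^{-1/2}$. Letting $n\to\infty$ and then $J\to\infty$ in \eqref{eq:long} and \eqref{eq:short}, we obtain
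\[
\|B_n\|_{\rm op}\to0,\qquad\limsup_n\tfrac12\|B_n\|_F^2\le\cI(h).
\]
The bounds for $p=2$ show that $\Sigma^{-1/2}\Sigma_{1/\sqrt N}\Sigma^{-1/2}=\Id+B_n+O(N^{-1/2})$ in the Frobenius norm. With the standard normal vector $\zeta=\Sigma^{-1/2}Y$, a second order expansion of the Gaussian density gives
\[
\log\frac{dP_{n,\theta+h/\sqrt N}}{dP_{n,\theta}}=L_n(h)-\tfrac14\|B_n\|_F^2+o_P(1),\qquad L_n(h)=\tfrac12(\zeta^TB_n\zeta-\tr B_n).
\]
Consider any subsequence along which $\frac12\|B_n\|_F^2\to\varsigma^2$. Then $L_n(h)\wconv\mathcal N(0,\varsigma^2)$, and it remains to show $\varsigma^2\ge\cI(h)$.

By the expansion, the total variation distance of $P_{n,\theta}$ and $P_{n,\theta+h/\sqrt N}$ converges to that of $\mathcal N(0,1)$ and $\mathcal N(\varsigma,1)$. By Lemma~\ref{lem:fclt}, the statistic $\sqrt N\langle T-\Gamma(\tau),\Omega(\tau)^{-1}A_\theta h\rangle$ converges to $\mathcal N(0,\cI_m(h))$ under the first law, and to $\mathcal N(\cI_m(h),\cI_m(h))$ under the second. A statistic cannot increase the total variation distance, so $\varsigma^2\ge\cI_m(h)$. Letting $m\to\infty$ completes the proof.
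\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eff}]
By invariance, \eqref{eq:Psi} and Proposition~\ref{prop:pilot},
\[
\Psi(\theta)=\Psi(\gamma_n\theta)=\Psi(\tilde\theta)+\langle\psi_{\tilde\theta},h_n\rangle+o_P(N^{-1/2}).
\]
Thus $\sqrt N(\widehat\Psi-\Psi(\theta))=\langle\psi_{\tilde\theta},\sqrt N(\widehat\theta-\gamma_n\theta)\rangle+o_P(1)$. By Theorem~\ref{thm:clt}, this converges to $\langle\psi_\theta,\G\rangle\sim\mathcal N(0,V_\theta)$ along all sequences $\theta_n\to\theta$. This gives uniformity, regularity, and the continuity of $V_\theta$, and hence the consistency of $V_{\tilde\theta}$.

By invariance, $\psi_\theta$ vanishes on the directions generated by $\mathfrak g$, which form the null space of $\cI$ and a complement of $\cH_\theta$. As the smooth directions are dense, $V_\theta$ is also the squared norm of $\psi_\theta$ on the smooth directions with respect to $\cI$. Theorem~\ref{thm:lan} and (H) give the lower bounds.
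\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
By Lemma~\ref{lem:info} and \eqref{eq:quarter}, the error $\varpi-\tilde\varpi$ of the pilot is $o_P(N^{-1/4})$ in $L^2$, and $o_P(1)$ uniformly on $D$. It takes the role of $h_n$ in \eqref{eq:taylor}. For fixed $b$, the minimization \eqref{eq:S} is now pointwise, and it is nondegenerate by Lemma~\ref{lem:info}. Thus $S_\theta$ is the sum of a multiplication operator and an operator of rank one, with coefficients which are bounded in $C^\eta$ and continuous in $\theta$ for the uniform norm. Lemma~\ref{lem:S}(b) then follows from \eqref{eq:product}, with target space $W^{-r}\times W^{-r}\times\R$, and the proof of Theorem~\ref{thm:clt} applies without $\gamma_n$.

In a direction $(v,w,b)$, the derivative of $\mu$ is a pointwise invertible linear function of $(\bar\partial u)\circ f$, where $u=v\circ f^{-1}$. The operator $\bar\partial:W^1(f(D))\to L^2(f(D))$ is onto, by means of the Cauchy transform. The derivative of $\kappa^*$ can be prescribed freely through $w$. Hence the smooth directions induce a dense set of perturbations of $\varpi$, and efficiency follows from Theorem~\ref{thm:lan} and (H).
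\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gof}]
The law of $\G$ is continuous in $\theta$, and the norm of its first component has a continuous distribution function which is strictly increasing on $(0,\infty)$. Hence $c_\alpha(\tilde\theta)\to c_\alpha(\theta)$ in probability. Under $\mathbb H_0$, we have $\widehat Q\le\|\widehat f-\gamma_n\circ f\|_{1-r}$ with probability tending to one, and Theorem~\ref{thm:clt} gives the first claim. Under $\mathbb H_1$, the compact set $\{\gamma\circ f_0:f_0\in\mathcal F_0,\gamma\in\mathcal U\}$ does not contain $f$, due to \eqref{ass:N}. Since $\widehat f\to f$ in $W^{1-r}$, the statistic $\widehat Q$ converges in probability to a positive number.
\end{proof}

\end{document}
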